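\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\lp}{lp}

\title{The approximation ratio of linear programming for fixed-degree polynomial optimization over the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximizing the absolute value of a form of degree $d$ in $n$ variables over the unit sphere is NP-hard already for $d=3$, and is usually approached through convex relaxations.
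How well linear programs of a given size can do has been open: the known bounds for general $d$ concern moment relaxations of bounded degree, and lose a polynomial factor when that degree is large.
We show that the best approximation ratio of an arbitrary linear programming relaxation with $M$ inequalities, where $n^{2d}\le M\le e^n$, is of order $(n/\log M)^{(d-1)/2}$, up to a factor $(\log\log M)^4$.
A program built from a regular grid is nearly optimal, and raising the objective to a power does not improve the exponents.
The same trade-off holds for random forms over the hypercube.
The lower bound is proved by writing the solution and the instance as random walks and coupling their steps with a signed weight.
\end{abstract}

\section{Introduction and preliminaries}

\subsection{Polynomial optimization over the sphere}

We write $\HH_{n,d}$ for the space of real forms of degree $d$ in $n$ variables, and $\Sph^{n-1}$ for the Euclidean unit sphere in $\R^n$. Given $f\in\HH_{n,d}$, we are interested in the quantity
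\[
\|f\|_\infty=\max_{x\in\Sph^{n-1}}|f(x)|.
\]
The degree $d\ge2$ is fixed and $n$ is large.

For $d=2$ this is an eigenvalue problem, while for $d=3$ it is NP-hard, by a result of Nesterov \cite{Nes}. Over the simplex, linear programs of polynomial size approximate the optimum of a fixed-degree polynomial within any fixed fraction of its range of values \cite{BK,KLP}. The guarantees for the sphere are much weaker. He, Li and Zhang \cite{HLZ} obtained the ratio $O(n^{d/2-1})$ in polynomial time, and So \cite{So} improved it to $O((n/\log n)^{d/2-1})$. Both methods compute eigenvalues. We ask what can be achieved by linear programming (LP), in the following sense.

For $x\in\Sph^{n-1}$ let $\ev_x$ be the functional $g\mapsto g(x)$. For a set $K$ of linear functionals we put $h_K(g)=\sup_{L\in K}L(g)$.

\begin{definition}[LP relaxation]\label{def:lp}
A polyhedron has \emph{size} at most $M$ if it is an affine image of a polyhedron defined by at most $M$ linear inequalities and any number of linear equations.
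An \emph{LP relaxation with power} $\ell\ge1$ is a polyhedron $K$ in the dual space of $\HH_{n,d\ell}$ that contains $\ev_x$ for all $x\in\Sph^{n-1}$. It gives the upper bound
\[
\lp_K(f)=\max\big\{h_K(f^\ell),\,h_K((-f)^\ell)\big\}^{1/\ell}\ \ge\ \|f\|_\infty\qquad(f\in\HH_{n,d}).
\]
Its \emph{ratio} is the supremum of $\lp_K(f)/\|f\|_\infty$ over all nonzero $f\in\HH_{n,d}$. We let $\rho(n,d,M)$ be the infimum of the ratios of all LP relaxations of size at most $M$, with any power.
\end{definition}

For $\ell=1$ this is the usual model of extended formulations \cite{Yan,BFPS}: the feasible region does not depend on $f$, but it is otherwise arbitrary. We allow larger powers because they are used in the following two results.

\begin{theorem}[(i) Bhattiprolu et al.\ \cite{BGGLT} and (ii) Ghosh \cite{Gho}]\label{thm:known}
Let $q\le n$ be a positive multiple of $2d$ and let $\ell=q/d$.
\begin{itemize}
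\item[(i)] The sum-of-squares relaxation of degree $q$, applied to $f^\ell$, is a semidefinite program of size $n^{O(q)}$ with ratio $O_d((n/q)^{d/2-1})$.
\item[(ii)] Let $d$ be even and $C>0$. Consider an LP relaxation whose variables are the moments of degree at most $q$, and whose constraints linearize the sphere equations and at most $n^{Cq}$ valid polynomial inequalities of degree at most $q$. Its ratio is at least
\[
\frac{c_{d,C}}{\sqrt{q\log n}}\Big(\frac nq\Big)^{(d-1)/2}.
\]
\end{itemize}
\end{theorem}

Two matters are left unresolved in \cite{Gho}: formulations that are not built from low-degree polynomials, and the correct dependence on $q$. For unrestricted formulations the closest work is that of Fawzi \cite{Faw}, which concerns $d=2$. He showed that a polytope which contains the $n\times n$ density matrices, and has at most twice their Gaussian width, has size at least $\exp(cn^{1/3})$. Strong size bounds are also known for constant-factor approximation of constraint satisfaction problems; see \cite{CLRS,KMR} and the recent paper of Pelleriti \cite{Pel}.

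Our main result determines the exponents of both $n$ and $\log M$ in $\rho(n,d,M)$, for every degree.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there are constants $c_d,C_d>0$ such that, for all sufficiently large $n$ and $n^{2d}\le M\le e^n$, one has
\[
\frac{c_d}{(\log\log M)^4}\Big(\frac n{\log M}\Big)^{(d-1)/2}\ \le\ \rho(n,d,M)\ \le\ C_d\Big(\frac n{\log M}\Big)^{(d-1)/2}.
\]
\end{theorem}

The upper bound combines known techniques, and the lower bound is the main contribution. We do not know whether the factor $(\log\log M)^4$ can be removed.

The lower bound rests on nonnegative factorizations and on Gaussian smoothing. We collect what we need about them first.

\subsection{Linear programs and nonnegative factorizations}

The next lemma is the easy direction of the factorization theorem of Yannakakis \cite{Yan}. We include the proof because we need the factors to be measurable. For a subset $K$ of a Euclidean space we write $h_K(c)=\sup_{w\in K}\langle c,w\rangle$.

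\begin{lemma}\label{lem:fact}
Let $K$ be a nonempty polyhedron of size at most $M$. There are nonnegative Borel functions $a_i,b_i$ such that
\[
h_K(c)-\langle c,w\rangle=\sum_{i=1}^Ma_i(w)\,b_i(c)\qquad\text{whenever }w\in K\text{ and }h_K(c)<\infty.
\]
\end{lemma}

\begin{proof}
Write $K=\pi(Q)$ with $Q=\{y\in A: s_1(y)\ge0,\dots,s_M(y)\ge0\}$, where $A$ is an affine space and $\pi,s_i$ are affine maps. If $h_K(c)<\infty$, LP duality gives $b\in\R^M_+$ such that $h_K(c)-\langle c,\pi(y)\rangle=\sum_ib_is_i(y)$ on $A$. Let $b(c)$ be the vector of least norm with this property. Let $y(w)$ be the point of least norm in $Q\cap\pi^{-1}(w)$, and put $a_i(w)=s_i(y(w))$. These functions are semialgebraic, hence Borel.
\end{proof}

\subsection{Gaussian smoothing}

Let $y$ be a standard Gaussian vector in $\R^n$. For a bounded Borel function $F$ and $s\ge0$, define
\[
P_sF(x)=\E\,F(x+\sqrt s\,y).
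\]
These operators preserve pointwise inequalities, commute with translations and satisfy $P_sP_{s'}=P_{s+s'}$. We use the same symbol in all dimensions. The Gaussian concentration inequality \cite[Theorem 5.5]{BLM} states that, for an $L$-Lipschitz function $W$,
\begin{equation}\label{eq:conc}
\E\exp\big(a(W(y)-\E W(y))\big)\le\exp(a^2L^2/2)\qquad(a\in\R).
\end{equation}
We need two further standard properties of $P_s$, neither of which involves the dimension.

\begin{lemma}\label{lem:heat}
Let $F\ge0$ be a bounded Borel function, $s>0$ and $x,h\in\R^n$.
\begin{itemize}
\item[(i)] One has $P_sF(x+h)^2\le e^{|h|^2/s}\,P_sF(x)\,P_sF(x+2h)$.
\item[(ii)] If $F\le1$, then $F_0=P_sF+e^{-s/8}$ satisfies $F_0(x+h)\le e^{1+|h|}F_0(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
The density $k$ of $\sqrt s\,y$ satisfies $k(v-h)^2=e^{|h|^2/s}k(v)k(v-2h)$. Hence (i) follows from the Cauchy--Schwarz inequality.

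For (ii), put $\delta=e^{-s/8}$. If $|h|>s$, then $F_0(x+h)\le2\le2e^{|h|}\delta\le2e^{|h|}F_0(x)$. Suppose $0<|h|\le s$, and let $\Lambda=\langle h,y\rangle/\sqrt s-|h|^2/(2s)$. A change of variables gives $P_sF(x+h)=\E[F(x+\sqrt s\,y)e^\Lambda]$, and also
\[
\E\big[e^\Lambda\mathbf 1_{\{\Lambda>|h|\}}\big]
=\mathrm{Prob}\Big(\frac{\langle h,y\rangle}{\sqrt s}+\frac{|h|^2}{2s}>|h|\Big)
\le\mathrm{Prob}\Big(\frac{\langle h,y\rangle}{|h|}>\frac{\sqrt s}2\Big)\le\delta .
\]
Therefore $F_0(x+h)\le e^{|h|}P_sF(x)+2\delta\le2e^{|h|}F_0(x)$.
\end{proof}

We will also use the identity behind Krivine's proof of Grothendieck's inequality \cite{Kri}; see also \cite{AN}. Here $B^N$ is the closed Euclidean unit ball of $\R^N$.

\begin{theorem}[Krivine \cite{Kri}]\label{thm:krivine}
Let $c_0=\frac2\pi\log(1+\sqrt2)>\frac12$. For every $N$ there are a probability space $\Omega$ and jointly measurable functions $\alpha,\beta:\Omega\times B^N\to\{-1,1\}$ such that, for all $u,v\in B^N$,
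\[
\E_\omega\,\alpha_\omega(u)=\E_\omega\,\beta_\omega(v)=0,\qquad
\E_\omega\,\alpha_\omega(u)\beta_\omega(v)=c_0\langle u,v\rangle .
\]
\end{theorem}

\subsection{Structure of the paper}

Section~\ref{sec:upper} constructs the relaxation that gives the upper bound in Theorem~\ref{thm:main}. Section~\ref{sec:functional} introduces a signed functional and shows that it is almost nonnegative on every short nonnegative factorization. We deduce the lower bound in Theorem~\ref{thm:main} in Section~\ref{sec:lower}. In Section~\ref{sec:random} we treat random objectives over an arbitrary feasible set, and apply the result to the hypercube. Section~\ref{sec:conclusion} compares linear and semidefinite programming and discusses the remaining gap. The Appendix contains a proof of Theorem~\ref{thm:krivine} in the form stated above.

\subsection{Notation}

We put $[n]=\{1,\dots,n\}$, and $x^I=\prod_{i\in I}x_i$ for $I\subseteq[n]$. The Euclidean norm is $|\cdot|$, and $\log$ is the natural logarithm. We take $\sgn0=1$. For $1\le p<\infty$, the norm $\|\cdot\|_p$ and the space $L^p$ refer to the standard Gaussian measure, and $\E F$ is the mean of $F$ for this measure. The function $(x,t)\mapsto F(x)G(t)$ is denoted by $F\otimes G$. The letters $c,C$ stand for positive absolute constants, and $c_d,C_d$ for positive constants depending only on $d$. Their values may change from line to line.

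\section{An LP relaxation based on the regular grid}\label{sec:upper}

We first construct a small set of unit vectors whose convex hull contains a large ball. Splitting the coordinates into blocks for this purpose goes back to Brieden et al.\ \cite{BGKKLS}, and such sets were applied to polynomial and tensor optimization in \cite{So,HHJL}. Within a block we use the regular grid of the simplex. We analyze it by averaging over the multinomial distribution, as in Nesterov \cite{Nes} and De Klerk, Laurent and Sun \cite{KLS}.

\begin{lemma}\label{lem:grid}
Let $1\le k\le n$ and $m=\lceil n/k\rceil$. There is a set $V\subseteq\Sph^{n-1}$ with $|V|\le m8^k$ such that $\frac1{2\sqrt m}B^n\subseteq\conv V$.
\end{lemma}

\begin{proof}
Suppose first that $k=n$. Let $V$ consist of the vectors $(\pm\sqrt{u_1},\dots,\pm\sqrt{u_k})$, where $ku$ is a nonnegative integer vector with sum $k$. Then $|V|\le2^k\binom{2k-1}k\le8^k$. Given a unit vector $x$, let $ku$ have the multinomial distribution with $k$ trials and probabilities $x_i^2$. Then $u_i$ has mean $x_i^2$ and variance $x_i^2(1-x_i^2)/k$, so that
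\[
\E\sum_i(\sqrt{u_i}-|x_i|)^2\le\sum_{i:\,x_i\ne0}\frac{\E(u_i-x_i^2)^2}{x_i^2}\le1 .
\]
Hence some $v\in V$ satisfies $|v-x|\le1$, that is, $\langle v,x\rangle\ge1/2$.

In general, partition $[n]$ into $m$ blocks of size at most $k$, and let $V$ be the union of the corresponding sets in the $m$ coordinate subspaces. A unit vector $x$ has norm at least $1/\sqrt m$ on some block. Thus $\max_{v\in V}\langle v,x\rangle\ge1/(2\sqrt m)$ for every unit vector $x$, which gives the inclusion.
\end{proof}

We use two known facts about sizes. By Ben-Tal and Nemirovski \cite{BN}, there is a polytope $D$ of size at most $Cn$ with $B^n\subseteq D\subseteq2B^n$. By Balas \cite{Bal}, the convex hull of $j$ polytopes, each of size at most $s$, has size at most $j(s+1)$.

\begin{theorem}\label{thm:upper}
For all sufficiently large $n$ and $n^{2d}\le M\le e^n$, there is an LP relaxation with power $1$, size at most $M$ and ratio at most $C_d(n/\log M)^{(d-1)/2}$.
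\end{theorem}

\begin{proof}
Put $k=\lfloor\log M/(9d)\rfloor$, so that $1\le k\le n$ for large $n$. Take $V$ and $m$ from Lemma~\ref{lem:grid}, and let $\theta=1/(2\sqrt m)\ge\sqrt{k/(8n)}$. Let $T_f$ be the symmetric $d$-linear form with $T_f(x,\dots,x)=f(x)$. For $v=(v_1,\dots,v_{d-1})\in V^{d-1}$ and $u\in D$ define
\[
L_{v,u}(f)=\theta^{1-d}\,T_f(v_1,\dots,v_{d-1},u),
\]
and let $K$ be the convex hull of these functionals.

If $x\in\Sph^{n-1}$, then $\theta x\in\conv V$, $x\in D$ and $f(x)=\theta^{1-d}T_f(\theta x,\dots,\theta x,x)$. By multilinearity, $\ev_x\in K$. The polarization formula shows that $|T_f|\le(d^d/d!)\|f\|_\infty$ on unit vectors. Hence the ratio of $K$ is at most $2e^d\theta^{1-d}$, which is of the required order. Finally, $K$ is the convex hull of $|V|^{d-1}$ linear images of $D$. Its size is therefore at most
\[
(n8^k)^{d-1}(Cn+1)\le(C+1)\,n^d\,8^{kd}\le(C+1)M^{1/2}M^{1/4}\le M .\qedhere
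\]
\end{proof}

\section{An almost positive functional}\label{sec:functional}

To exclude a short nonnegative factorization of a function $S$, it is enough to find a linear functional that is very negative on $S$ and almost nonnegative on products of nonnegative functions. This is the hyperplane separation method; see, for example, \cite{Rot}. Signed densities that correlate the instance with the solution come from pseudo-calibration \cite{BHKKMP}, and they were applied to linear programs in \cite{BR,Gho}. We attach one such density to each of many steps of a random walk.

\subsection{Definition and first properties}

Fix dimensions $n,N$ and an integer $r\ge2$, and set
\begin{equation}\label{eq:param}
\lambda=\lceil\log_2r\rceil,\qquad\eta=\lambda^{-2},\qquad\kappa=e^{56},\qquad\eps=\frac{\eta^2}{8\kappa^2}.
\end{equation}
Thus $\eps\ge c/(\log r)^4$. Let $p:\R^n\to\R^N$ be a Borel map such that, for a standard Gaussian vector $y$,
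\begin{equation}\label{eq:p}
\E\,p(y)=0,\qquad\E\langle v,p(y)\rangle^2\le|v|^2\quad\text{for all }v\in\R^N .
\end{equation}
Let $y_1,\dots,y_{2r}\in\R^n$ and $z_1,\dots,z_{2r}\in\R^N$ be independent standard Gaussian vectors. The normalized sums
\[
\bar y=\frac{y_1+\dots+y_{2r}}{\sqrt{2r}},\qquad\bar z=\frac{z_1+\dots+z_{2r}}{\sqrt{2r}}
\]
are again standard Gaussian. For $S\in L^2(\R^n\times\R^N)$ we define
\begin{equation}\label{eq:Phi}
\Phi(S)=\E\Big[S(\bar y,\bar z)\prod_{j=1}^r\big(1+\eps\langle p(y_j),z_j\rangle\big)\Big].
\end{equation}
The product is square integrable, so $\Phi$ is well defined. Only the first $r$ steps are weighted. The other $r$ steps serve to smooth $S$.

\begin{lemma}\label{lem:basic}
For $F\in L^2(\R^n)$ and $G\in L^2(\R^N)$ one has
\[
\Phi(F\otimes1)=\E F,\qquad\Phi(1\otimes G)=\E G,\qquad|\Phi(F\otimes G)|\le\|F\|_2\|G\|_2 .
\]
\end{lemma}

\begin{proof}
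For the two identities, integrate first over the $z_j$ or over the $y_j$, respectively. The integral operator with kernel $1+\eps\langle p(y),z\rangle$ maps $H\in L^2(\R^N)$ to the function $\E H+\eps\langle p(\cdot),\E[H(z)z]\rangle$. By \eqref{eq:p} and Bessel's inequality, the squared norm of this function is at most
\[
(\E H)^2+|\E[H(z)z]|^2\le\|H\|_2^2 .
\]
So this operator is a contraction, and so is the operator with kernel $1$. A tensor product of contractions between Hilbert spaces is a contraction. Applying this to the functions $F(\bar y)$ and $G(\bar z)$ gives the inequality.
\end{proof}

\subsection{Positivity analysis}

In our applications $\langle p(y_j),z_j\rangle$ has standard deviation of order $\sqrt N$, so the weight in \eqref{eq:Phi} is far from being nonnegative. Nevertheless, we have the following bound, which depends on neither $n$ nor $N$.

\begin{theorem}\label{thm:pos}
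Let $S\in L^4(\R^n\times\R^N)$ be of the form $S=\sum_{i=1}^MF_i\otimes G_i$, where all $F_i,G_i$ are nonnegative Borel functions. Then
\[
\Phi(S)\ge-5Me^{-r/24}\|S\|_4 .
\]
\end{theorem}

We will integrate out the weighted steps one at a time, and show that a product of positive functions remains an average of such products. The factors that occur belong to the following classes.

A Borel function $F$ on a Euclidean space is \emph{$0$-regular} if it is bounded above and below by positive constants and satisfies $F(x+h)\le e^{1+|h|}F(x)$ for all $x,h$. For $j\ge1$, it is \emph{$j$-regular} if $F=\varphi\cdot P_1F'$, where $F'$ is $(j-1)$-regular and $\varphi$ is a Borel function with values in $[e^{-\eta},e^\eta]$.

The multipliers $\varphi$ need not be continuous, and $r$ of them may change $F$ by a factor $e^{\eta r}$. The first auxiliary result says that their effect on the scale of one step stays bounded. Its proof uses the dyadic argument by which Zygmund \cite{Zyg} bounds first differences in terms of second differences.

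\begin{lemma}\label{lem:harnack}
If $0\le j<r$ and $F$ is $j$-regular, then $P_1(F^2)\le\kappa^2(P_1F)^2$ everywhere.
\end{lemma}

\begin{proof}
Let $F_0,F_1,\dots,F_j=F$ be the functions given by the definition. Induction on $l$ shows that
\begin{equation}\label{eq:sandwich}
e^{-\eta l}P_lF_{j-l}\le F\le e^{\eta l}P_lF_{j-l}\qquad(l=0,1,\dots,j).
\end{equation}
The function $W=\log F$ is bounded. For $a>0$ put
\[
\mu(a)=\sup_x\,\sup_{|h|\le a}\big(W(x+h)-W(x)\big).
\]
The defining inequality for $F_0$ passes to $P_jF_0$ by averaging. Hence \eqref{eq:sandwich} with $l=j$ gives
\begin{equation}\label{eq:top}
\mu(a)\le1+a+2\eta j .
\end{equation}
For $1\le l\le j$, relation \eqref{eq:sandwich} and Lemma~\ref{lem:heat}(i) give
\[
F(x+h)^2\le e^{4\eta l+|h|^2/l}F(x)F(x+2h).
\]
Dividing by $F(x)^2$ and taking logarithms, we get $2\mu(a)\le\mu(2a)+4\eta l+a^2/l$. The choice $a=2^i$ and $l=\lambda2^i$ yields
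\begin{equation}\label{eq:dyadic}
\frac{\mu(2^i)}{2^i}\le\frac{\mu(2^{i+1})}{2^{i+1}}+\frac5{2\lambda}\qquad\text{for all integers }i\ge0\text{ with }\lambda2^i\le j .
\end{equation}
Let $m\ge0$ be the least integer with $\lambda2^m>j$. Since $j<r\le2^\lambda$, we have $m\le\lambda$. By \eqref{eq:top}, $\mu(2^m)/2^m\le2+2\eta\lambda\le4$. Summing \eqref{eq:dyadic} over $i<m$ gives $\mu(1)\le4+5/2<7$. Cutting a segment into pieces of length at most $1$, we obtain
\[
|W(x)-W(x')|\le7+7|x-x'|\qquad\text{for all }x,x'.
\]
It follows that $\widetilde W(x)=\inf_{x'}\big(W(x')+7|x-x'|\big)$ is $7$-Lipschitz and satisfies $W-7\le\widetilde W\le W$. Now \eqref{eq:conc} and Jensen's inequality give
\[
P_1(F^2)\le e^{14}P_1\big(e^{2\widetilde W}\big)\le e^{14+98}\exp\big(2P_1\widetilde W\big)\le e^{112}(P_1F)^2 .\qedhere
\]
\end{proof}

The second auxiliary result describes one weighted step. For a bounded Borel function $S$ on $\R^n\times\R^N$, let
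\[
\cA S(x,t)=\E\big[S(x+y,t+z)\big(1+\eps\langle p(y),z\rangle\big)\big],
\]
where $y$ and $z$ are independent standard Gaussian vectors.

\begin{lemma}\label{lem:step}
Let $0\le j<r$, and let $F$ and $G$ be $j$-regular functions on $\R^n$ and $\R^N$. Then
\[
\cA(F\otimes G)=\E_\omega\,F_\omega\otimes G_\omega ,
\]
where $F_\omega$ and $G_\omega$ are jointly measurable, uniformly bounded families of $(j+1)$-regular functions.
\end{lemma}

\begin{proof}
Define the Borel maps
\[
u(x)=\frac{\E[F(x+y)p(y)]}{\kappa\,P_1F(x)},\qquad v(t)=\frac{\E[G(t+z)z]}{\kappa\,P_1G(t)} .
\]
For a unit vector $w\in\R^N$, the Cauchy--Schwarz inequality, \eqref{eq:p} and Lemma~\ref{lem:harnack} show that
\[
\E[F(x+y)\langle w,p(y)\rangle]\le P_1(F^2)(x)^{1/2}\le\kappa P_1F(x).
\]
Thus $u(x)\in B^N$, and in the same way $v(t)\in B^N$. By the definition of $\cA$,
\[
\cA(F\otimes G)(x,t)=P_1F(x)\,P_1G(t)\,\big(1+\eps\kappa^2\langle u(x),v(t)\rangle\big).
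\]
Put $a=\kappa\sqrt{\eps/c_0}$, so that $a\le\eta/2$ by \eqref{eq:param}. Theorem~\ref{thm:krivine} gives the exact identity
\[
1+\eps\kappa^2\langle u(x),v(t)\rangle=\E_\omega\big(1+a\alpha_\omega(u(x))\big)\big(1+a\beta_\omega(v(t))\big).
\]
Since $\eta\le1$, both factors on the right lie in $[1-\eta/2,1+\eta/2]\subseteq[e^{-\eta},e^\eta]$. So we may take $F_\omega=(1+a\,\alpha_\omega\circ u)P_1F$ and $G_\omega=(1+a\,\beta_\omega\circ v)P_1G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
We claim that $\cA^{r-j}(F\otimes G)\ge0$ everywhere if $F$ and $G$ are $j$-regular and $0\le j\le r$. This is clear for $j=r$. For $j<r$, Lemma~\ref{lem:step} and Fubini's theorem give
\[
\cA^{r-j}(F\otimes G)=\E_\omega\,\cA^{r-j-1}(F_\omega\otimes G_\omega),
\]
and the claim follows by downward induction.

Now let $F,G$ be any Borel functions with values in $[0,1]$, and put $\delta=e^{-r/8}$. By Lemma~\ref{lem:heat}(ii), the functions
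\[
F_0=P_r\big[F(\cdot/\sqrt{2r})\big]+\delta,\qquad G_0=P_r\big[G(\cdot/\sqrt{2r})\big]+\delta
\]
are $0$-regular. Integrating first over the $r$ unweighted steps in \eqref{eq:Phi}, we find
\[
\Phi\big((F+\delta)\otimes(G+\delta)\big)=\cA^r(F_0\otimes G_0)(0,0)\ge0 .
\]
By Lemma~\ref{lem:basic} this means that
\begin{equation}\label{eq:bounded}
\Phi(F\otimes G)\ge-\delta\,\E F-\delta\,\E G-\delta^2\ge-3\delta .
\end{equation}

Next let $F,G\ge0$ satisfy $\|F\|_4=\|G\|_4=1$. Put $\Theta=\delta^{-1/3}$, $F'=\min(F,\Theta)$ and $G'=\min(G,\Theta)$. Since $0\le F-F'\le F^2/\Theta$, we have $\|F-F'\|_2\le1/\Theta$, and likewise for $G$. Lemma~\ref{lem:basic} and \eqref{eq:bounded} give
\[
\Phi(F\otimes G)\ge\Phi(F'\otimes G')-\frac2\Theta\ge-3\delta\Theta^2-\frac2\Theta=-5e^{-r/24}.
\]

Finally, discard the terms of $S$ that vanish almost everywhere. Each remaining term satisfies $0\le F_i\otimes G_i\le S$, and hence $\|F_i\|_4\|G_i\|_4\le\|S\|_4$. Rescaling the last inequality and summing over $i$ completes the proof.
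\end{proof}

\section{Lower bound for polynomial optimization over the sphere}\label{sec:lower}

\subsection{Moments of a random form}

In this section $N=n^d$, and we index the coordinates of $t\in\R^N$ by $[n]^d$. We put
\[
f_t(x)=\sum_{i_1,\dots,i_d}t_{i_1\dots i_d}\,x_{i_1}\cdots x_{i_d}=\langle t,x^{\otimes d}\rangle .
\]
We choose $p(y)_{i_1\dots i_d}=y_{i_1}\cdots y_{i_d}$ if $i_1<\dots<i_d$, and $p(y)_{i_1\dots i_d}=0$ otherwise. The nonzero coordinates of $p$ are orthonormal and have mean zero, so \eqref{eq:p} holds. The next lemma bounds the true optimum of $f_t$ from above, and the value that $\Phi$ assigns to its powers from below.

\begin{lemma}\label{lem:moments}
Let $1\le\ell\le n$ and $r\ge2\ell$.
\begin{itemize}
\item[(i)] For a standard Gaussian vector $t$, one has $\big(\E\|f_t\|_\infty^{4\ell}\big)^{1/(4\ell)}\le2\cdot4^d\sqrt n$.
\item[(ii)] The function $Z(x,t)=f_t(x)^\ell$ satisfies
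\[
\Phi(Z)\ge\left(\frac\eps4\binom nd(2r)^{-(d-1)/2}\right)^{\ell}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take $V$ from Lemma~\ref{lem:grid} with $k=n$. By multilinearity, $\|f_t\|_\infty$ is at most $2^d$ times the maximum of $|\langle t,v_1\otimes\dots\otimes v_d\rangle|$ over $v_1,\dots,v_d\in V$. These are the absolute values of at most $8^{nd}$ standard Gaussian variables, each with $L^{4n}$ norm at most $\sqrt{4n}$. So the $L^{4n}$ norm of the maximum is at most $8^{d/4}\sqrt{4n}$. Since $4\ell\le4n$, this proves (i).

For (ii), note that the integrand in \eqref{eq:Phi} is a polynomial with nonnegative coefficients in the coordinates of the $y_j$ and $z_j$. Every monomial in independent standard Gaussian variables has nonnegative mean. Hence deleting terms cannot increase $\Phi(Z)$.

Write $\zeta_j=\langle p(y_j),z_j\rangle$, and let $\succeq$ denote coefficientwise comparison. Keeping in $f_{\bar z}(\bar y)$ only terms whose $d+1$ factors come from one and the same weighted step, we get
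\[
f_{\bar z}(\bar y)\succeq(2r)^{-(d+1)/2}(\zeta_1+\dots+\zeta_r).
\]
The multinomial theorem then gives
\[
f_{\bar z}(\bar y)^\ell\prod_{j=1}^r(1+\eps\zeta_j)\ \succeq\ (2r)^{-(d+1)\ell/2}\,\eps^\ell\,\ell!\sum_{J\subseteq[r],\,|J|=\ell}\ \prod_{j\in J}\zeta_j^2 .
\]
The $\zeta_j$ are independent, with $\E\zeta_j^2=\binom nd$. Moreover, $\ell!\binom r\ell=r(r-1)\cdots(r-\ell+1)\ge(r/2)^\ell$. Taking expectations proves (ii).
\end{proof}

\subsection{Analysis of the ratio}

\begin{theorem}\label{thm:lower}
For all $n\ge1$ and $M\ge16$, every LP relaxation of size at most $M$, with any power, has ratio at least
\[
\frac{c_d}{(\log\log M)^4}\Big(\frac n{\log M}\Big)^{(d-1)/2}.
\]
\end{theorem}

\begin{proof}
Let $K$ have power $\ell$ and finite ratio $\rho$, and put $q=d\ell$. Since $\rho\ge1$, the claim holds with a suitable $c_d$ when $n-1\le\log_2(M+1)$. So assume that $n-1>\log_2(M+1)$. By Lemma~\ref{lem:fact},
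\begin{equation}\label{eq:slack}
h_K(f^\ell)-f(x)^\ell=\sum_{i=1}^Ma_i(\ev_x)\,b_i(f^\ell)\qquad(f\in\HH_{n,d},\ x\in\Sph^{n-1}).
\end{equation}

We first bound the power. The forms $f^\ell$ include all $q$-th powers of linear forms, so they span $\HH_{n,q}$. By \eqref{eq:slack}, their restrictions to the sphere lie in a space of dimension at most $M+1$. Thus
\[
M+1\ge\binom{n-1+q}{q}\ge2^{\min(q,\,n-1)},
\]
and consequently $q\le\log_2(M+1)<n$.

Put $r=\lceil24\log(5M+5)\rceil$, so that $r\ge2\ell$. Define
\[
A(x)=|x|^q,\qquad B(t)=\rho^\ell\|f_t\|_\infty^\ell,\qquad S=A\otimes B-Z,
\]
with $Z$ as in Lemma~\ref{lem:moments}. The definition of the ratio gives $B(t)\ge h_K(f_t^\ell)$. For $x\ne0$, relation \eqref{eq:slack} and homogeneity yield
\[
S(x,t)=|x|^q\big(B(t)-h_K(f_t^\ell)\big)+\sum_{i=1}^M|x|^q\,a_i(\ev_{x/|x|})\,b_i(f_t^\ell),
\]
and $S(0,t)=0$. Hence $S$ is a sum of $M+1$ products of nonnegative functions. Moreover, $0\le S\le2A\otimes B$. By Theorem~\ref{thm:pos} and the choice of $r$, we have $\Phi(S)\ge-\|S\|_4$. Together with Lemma~\ref{lem:basic}, this gives
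\[
\Phi(Z)\le\Phi(A\otimes B)+\|S\|_4\le3\|A\|_4\|B\|_4 .
\]
Now $\|A\|_4^4=n(n+2)\cdots(n+4q-2)\le(5n)^{2q}$. We insert this and both parts of Lemma~\ref{lem:moments}, and take $\ell$-th roots:
\[
\frac\eps4\binom nd(2r)^{-(d-1)/2}\le3\,(5n)^{d/2}\cdot2\cdot4^d\sqrt n\,\rho .
\]
Since $n>q\ge d$, we have $\binom nd\ge(n/d)^d$. Therefore $\rho\ge c_d\,\eps\,(n/r)^{(d-1)/2}$. It remains to note that $r\le C\log M$ and $\eps\ge c/(\log\log M)^4$.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove Theorem~\ref{thm:main}. In the parameters of Theorem~\ref{thm:known}, the lower bound reads as follows.

\begin{corollary}\label{cor:q}
Let $C>0$, $n\ge3$ and $1\le q\le n$. Every LP relaxation of size at most $n^{Cq}$ has ratio at least
\[
\frac{c_{d,C}}{(\log n)^{(d+7)/2}}\Big(\frac nq\Big)^{(d-1)/2}.
\]
\end{corollary}

Compared with Theorem~\ref{thm:known}(ii), this drops all restrictions on the formulation, covers odd degrees, and replaces the loss $\sqrt q$ by a power of $\log n$. For bounded $q$, the bound of \cite{Gho} is slightly larger on its own class of programs. Theorem~\ref{thm:upper} shows that, for $d\ge4$, this larger bound does not extend to all linear programs of polynomial size.

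\begin{example}
For cubic forms, Theorem~\ref{thm:main} gives
\[
\frac{cn}{\log M\,(\log\log M)^4}\le\rho(n,3,M)\le\frac{Cn}{\log M}.
\]
A semidefinite program of polynomial size has ratio $O(\sqrt n)$, by Theorem~\ref{thm:known}(i). To reach this ratio with a linear program, $\exp(O(\sqrt n))$ inequalities suffice and $\exp(\Omega(\sqrt n/\log^4n))$ are necessary.
\end{example}

\section{Lower bounds for random objectives}\label{sec:random}

The functional $\Phi$ is not tied to the sphere. For a nonempty polyhedron $K\subseteq\R^N$, let $w(K)=\E\,h_K(t)$, where $t$ is a standard Gaussian vector. This is the Gaussian width of $K$, that is, the expected value of the linear program on a random objective. For a bounded Borel map $X:\R^n\to\R^N$, put
\[
X_r(y)=\E_{y'}\,X\Big(\frac{y+\sqrt{2r-1}\,y'}{\sqrt{2r}}\Big),
\]
and let $\Sigma_r$ be the covariance matrix of $X_r(y)$. Here $y$ and $y'$ are independent standard Gaussian vectors.

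\begin{theorem}\label{thm:width}
If $K$ has size at most $M$ and contains the image of $X$, then for every integer $r\ge24\log(5M)$ one has
\[
w(K)\ge\frac{c\sqrt r}{(\log r)^4}\,\tr\Sigma_r^{1/2}.
\]
\end{theorem}

\begin{proof}
If $K$ is unbounded, then $w(K)=\infty$. So let $K$ be bounded, with diameter $\Delta$. The function $\nu(t)=h_K(t)+h_K(-t)$ is $\Delta$-Lipschitz, and $2w(K)=\E\nu\ge\sqrt{2/\pi}\,\Delta$. Hence \eqref{eq:conc} gives $\|\nu\|_4\le Cw(K)$.

Put $Y(x,t)=\langle t,X(x)\rangle$ and $S(x,t)=h_K(t)-Y(x,t)$. Then $0\le S(x,t)\le\nu(t)$, and $S$ is a sum of $M$ products of nonnegative functions by Lemma~\ref{lem:fact}. For any $p$ satisfying \eqref{eq:p}, Theorem~\ref{thm:pos} and Lemma~\ref{lem:basic} give
\begin{equation}\label{eq:Y}
\Phi(Y)\le w(K)+\|\nu\|_4\le Cw(K).
\end{equation}
As $Y$ is linear in $t$, we can compute $\Phi(Y)$ exactly by integrating first over the $z_j$:
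\[
\Phi(Y)=\frac\eps{\sqrt{2r}}\sum_{j=1}^r\E\langle p(y_j),X(\bar y)\rangle=\eps\sqrt{r/2}\;\E\langle p(y),X_r(y)\rangle .
\]
Choose $p=R(X_r-\E X_r)$, where $R$ is the pseudoinverse of $\Sigma_r^{1/2}$. The covariance matrix of $p$ is an orthogonal projection, so \eqref{eq:p} holds. Moreover, $\E\langle p,X_r\rangle=\tr(R\Sigma_r)=\tr\Sigma_r^{1/2}$. Substituting in \eqref{eq:Y} proves the theorem.
\end{proof}

We apply this to the maximization of $\sum_{|I|=d}t_Is^I$ over $s\in\{-1,1\}^n$, where the coefficients $t_I$ are independent standard Gaussian variables. Let $w(n,d,M)$ be the infimum of $w(K)$ over the polyhedra of size at most $M$ that contain all the vectors $\chi(s)=(s^I)_{|I|=d}$.

\begin{corollary}\label{cor:cube}
For all sufficiently large $n$ and $n^{2d}\le M\le e^n$, one has
\[
\frac{c_d}{(\log\log M)^4}\cdot\frac{n^d}{(\log M)^{(d-1)/2}}\ \le\ w(n,d,M)\ \le\ C_d\,\frac{n^d}{(\log M)^{(d-1)/2}}.
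\]
The lower bound holds for all $n\ge d$ and $M\ge16$.
\end{corollary}

\begin{proof}
Take $X(x)=\chi(\sgn x_1,\dots,\sgn x_n)$ and $r=\lceil24\log(5M)\rceil$. Then $X_r(y)_I=\prod_{i\in I}\sigma(y_i)$, where $\sigma(a)=\E\sgn(a+\sqrt{2r-1}\,g)$ for a standard Gaussian variable $g$. The function $\sigma$ is odd, so $\Sigma_r$ is $\|\sigma\|_2^{2d}$ times the identity matrix. Also $\|\sigma\|_2\ge\E[g\,\sigma(g)]=(\pi r)^{-1/2}$. Hence $\tr\Sigma_r^{1/2}\ge\binom nd(\pi r)^{-d/2}$, and Theorem~\ref{thm:width} gives the lower bound.

For the upper bound, put $k=\lfloor\log M/(2d)\rfloor$ and partition $[n]$ into $m=\lceil n/k\rceil$ blocks of size at most $k$. Group the sets $I$ according to the collection $J$ of blocks that they meet. There are at most $m^d$ groups. Let $N_J$ be the number of sets in group $J$, and let $K_J$ be the convex hull of the projections of the vectors $\chi(s)$ onto these $N_J$ coordinates. Then $K_J$ has at most $2^{dk}$ vertices, each of norm $\sqrt{N_J}$.

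The product $K=\prod_JK_J$ contains every $\chi(s)$ and has size at most $m^d2^{dk}\le M$. The expected maximum of $j$ centered Gaussian variables of variance $v$ is at most $\sqrt{2v\log j}$. Therefore
\[
w(K)\le\sum_J\sqrt{2dkN_J}\le\sqrt{2dk\,m^d\binom nd}\le C_d\,n^dk^{-(d-1)/2}.\qedhere
\]
\end{proof}

The true maximum over the hypercube has expectation $O(n^{(d+1)/2})$. So linear programs overestimate it by at least the factor in Theorem~\ref{thm:lower}.

\begin{example}
Let $K$ be an LP relaxation for the sphere with power $1$ and size at most $M$. Its image under the map $L\mapsto(n^{d/2}L(x^I))_{|I|=d}$ contains every $\chi(s)$, because $s/\sqrt n\in\Sph^{n-1}$. By Jensen's inequality, setting some coefficients of the Gaussian form $f_t$ to zero does not increase $\E\,h_K(f_t)$. Corollary~\ref{cor:cube} thus gives
\[
\E\,h_K(f_t)\ge\frac{c_d\sqrt n}{(\log\log M)^4}\Big(\frac n{\log M}\Big)^{(d-1)/2},
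\]
whereas $\E\|f_t\|_\infty\le C_d\sqrt n$ by Lemma~\ref{lem:moments}(i). Hence Gaussian forms are nearly worst-case instances for linear programming, in every degree and throughout the range of sizes in Theorem~\ref{thm:main}. For $d=2$ and a constant factor, the bound requires $\log M\ge cn/\log^8n$, compared with $\log M\ge cn^{1/3}$ in \cite{Faw}.
\end{example}

\section{Concluding remarks}\label{sec:conclusion}

Corollary~\ref{cor:q} and Theorem~\ref{thm:known}(i) separate linear from semidefinite programming at size $n^{O(q)}$. The ratio of any linear program exceeds that of the sum-of-squares relaxation by a factor at least
\[
\frac{c_{d,C}}{(\log n)^{(d+7)/2}}\sqrt{\frac nq}\,.
\]
This tends to infinity for all $q=o(n/\log^{d+7}n)$. Ghosh \cite{Gho} obtained such a separation for moment relaxations with $q=o(\sqrt{n/\log n})$.

The proof also explains the exponent of $\log M$. A program with $M$ inequalities leads to walks with $r\approx\log M$ steps. The objective has degree $d$ in the solution and degree $1$ in the instance, so one weighted step contributes an amount proportional to $r^{-(d+1)/2}$. Theorem~\ref{thm:pos} allows $r$ steps to be weighted together. Their contributions add up to $r^{-(d-1)/2}$, which matches the grid construction of Section~\ref{sec:upper}.

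The factor $(\log\log M)^4$ has a single source. In Lemma~\ref{lem:harnack} an error of order $\sqrt\eta$ is summed over $\log_2r$ scales, and Lemma~\ref{lem:step} needs $\eps$ to be of order $\eta^2$. If Theorem~\ref{thm:pos} holds with an absolute constant $\eps>0$, then the two sides of Theorem~\ref{thm:main} agree up to a factor depending only on $d$, and so do those of Corollary~\ref{cor:cube}. We leave this open.

\appendix
\section{Proof of Theorem~\ref{thm:krivine}}

We follow Krivine's construction, and check that it yields measurable functions on the whole ball. For $u,v\in B^N$ define unit vectors in $\R^{N+2}$ by
\[
\hat u=\big(u,\sqrt{1-|u|^2},0\big),\qquad\check v=\big(v,0,\sqrt{1-|v|^2}\big),
\]
so that $\langle\hat u,\check v\rangle=\langle u,v\rangle$. Put $b=\log(1+\sqrt2)$ and $b_k=b^{2k+1}/(2k+1)!$. Then $\sum_{k\ge0}b_k=\sinh b=1$. Let $\omega=(\xi_0,\xi_1,\dots)$, where the $\xi_k$ are independent standard Gaussian vectors in $(\R^{N+2})^{\otimes(2k+1)}$. Define
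\[
U_\omega(u)=\sum_{k\ge0}\sqrt{b_k}\,\big\langle\xi_k,\hat u^{\otimes(2k+1)}\big\rangle,\qquad
V_\omega(v)=\sum_{k\ge0}(-1)^k\sqrt{b_k}\,\big\langle\xi_k,\check v^{\otimes(2k+1)}\big\rangle .
\]
We have $\sum_k\sqrt{b_k}\,\E|\xi_k|\le\sum_k\sqrt{b_k(N+2)^{2k+1}}<\infty$. After removing a null set of $\omega$, both series therefore converge uniformly on $B^N$. Their sums are jointly measurable.

For fixed $u$ and $v$, the variables $U_\omega(u)$ and $V_\omega(v)$ are jointly Gaussian, with mean $0$, variance $1$ and covariance
\[
\sum_{k\ge0}(-1)^kb_k\langle u,v\rangle^{2k+1}=\sin\big(b\langle u,v\rangle\big).
\]
Let $\alpha_\omega=\sgn U_\omega$ and $\beta_\omega=\sgn V_\omega$. Both have mean zero. The signs of two jointly Gaussian standard variables with correlation $\tau$ have correlation $\frac2\pi\arcsin\tau$. Since $b<\pi/2$, we obtain
\[
\E_\omega\,\alpha_\omega(u)\beta_\omega(v)=\frac2\pi\arcsin\sin\big(b\langle u,v\rangle\big)=c_0\langle u,v\rangle .
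\]
This proves the theorem. \qed

\end{document}
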